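\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\title[Well-posedness for singular multiplicative SDEs]{The threshold for weak well-posedness of singular multiplicative SDEs with additive fractional noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider It\^o equations in $\R^d$ with a possibly degenerate diffusion coefficient in $L^p$, $p\geq2$, perturbed by an additive fractional Brownian motion with Hurst parameter $H$. We prove weak existence and uniqueness in law if $2H(1+d/p)<1$, and weak existence in the case of equality if $p>2$. In particular, all bounded measurable coefficients are allowed when $H<1/2$. For $d\geq 2$ the threshold is sharp: uniqueness can fail whenever $2H(1+d/p)>1$.
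\end{abstract}
\maketitle

\section{Introduction}
Let $B$ be an $n$-dimensional Brownian motion, let $\sigma:\R^d\to\mathbb{M}^{d\times n}$ be a Borel function, and consider
\[
dY_t=\sigma(Y_t)dB_t,\qquad Y_0=x_0\in\R^d .
\]
This equation may have no weak solution, even for bounded $\sigma$ \cite{ES85}. Uniform ellipticity gives existence for bounded $\sigma$ \cite{Kry80}, but it does not give uniqueness in law when $d\geq3$ \cite{Nad97}.

We show that an additive fractional Brownian motion $w$ of small enough Hurst parameter $H$ gives both, without any ellipticity. We thus study $dY=\sigma(Y)dB-dw$, which in terms of $X=Y+w$ reads
\begin{equation}\label{main}
X_t=x_0+\int_0^t\sigma(X_s-w_s)dB_s,\qquad t\in[0,T].
\end{equation}
The closest earlier work is due to Bechtold and Hofmanov\'a \cite[Theorem 1.1]{BH22}. For $\sigma\in L^p$, $2\leq p<\infty$, they prove that \eqref{main} has a weak solution for almost every fixed path $w$, provided
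\begin{equation}\label{old}
p>d\qquad\text{and}\qquad \frac1H>2+\max\Big(\frac{4d}{p},\frac{3d}{2}\Big).
\end{equation}
Their proof uses the averaging operators of \cite{CG16} and sewing. It was later adapted to SPDEs \cite{BHa23} and to distribution dependent equations \cite{HLP25}. The case where $B$ is replaced by a fractional Brownian motion of index larger than $1/2$ is treated in \cite{GH20}. We know of no improvement of \eqref{old}, and of no uniqueness result for \eqref{main} with measurable $\sigma$ and $H<1/2$.

Singular drifts are much better understood. For these we refer to \cite{GG22} for the subcritical theory, to \cite{BLM25} for optimal weak existence with $L^p$ drifts, and to \cite{BM24,BLM26} for weak and strong uniqueness. As in those works, scaling suggests what to expect. The process $\lambda^{-H}Y_{\lambda t}$ solves an equation of the same type, whose coefficient has $L^p$ norm $\lambda^{\kappa/2}\norm{\sigma}_{L^p}$, where
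\[
\kappa:=1-2H(1+d/p).
\]
So $w$ dominates at small scales when $\kappa>0$.

To reach this range we keep $w$ random. We apply It\^o's formula to $X$ conditionally on $w$, and integrate the second derivatives by parts against the Gaussian increments of $w$. Over a time $h$ the two derivatives cost $h^{-2H}$ and the singularity of $\sigma\sigma^*$ costs $h^{-2Hd/p}$. The product $h^{\kappa-1}$ is integrable exactly when $\kappa>0$, and this gives Krylov estimates. For uniqueness we repeat the step more than $1/\kappa$ times on a short interval, and then compare a solution with the mollified equation one interval at a time. Integration by parts against joint Gaussian densities goes back, in this field, to \cite{Dav07,BNP20}. The interval-by-interval comparison is Lindeberg's replacement method.

We use the following notion of solution.

\begin{definition}\label{def}
A \emph{basis} is a complete filtered probability space $(\Omega,\F,(\F_t),\Pp)$ with continuous adapted processes $B$ and $w$, where $w$ is a $d$-dimensional fractional Brownian motion with natural filtration $(\F^w_t)$, such that
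\begin{itemize}
\item[(A1)] $B$ is a Brownian motion for the filtration $(\F_t\vee\F^w_T)_t$;
\item[(A2)] $\F_t$ and $w$ are conditionally independent given $\F^w_t$, for every $t$.
\end{itemize}
A \emph{non-anticipating weak solution} is a basis with a continuous adapted process $X$ such that, almost surely, $\int_0^T|\sigma(X_s-w_s)|^2ds<\infty$ and \eqref{main} holds.
\end{definition}

These are compatibility conditions in the sense of \cite{Kur14}. They hold in the usual setting of \cite{NO02}, where $w$ is the Volterra transform of a process $W$ and $(B,W)$ is an $(\F_t)$-Brownian motion. By (A1), for almost every $w$ the conditional law of $(X,B)$ given $w$ is a weak solution of \eqref{main} for that fixed path, which is the kind of solution sought in \cite{BH22}. All our stochastic integrals are classical It\^o integrals. Our main result is the following.

\begin{theorem}\label{thm:main}
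Let $d,n\geq1$, $p\in[2,\infty)$, $\sigma\in L^p+L^\infty$, $x_0\in\R^d$ and $T>0$.
\begin{itemize}
\item[(i)] If $2H(1+d/p)<1$, then \eqref{main} has a non-anticipating weak solution, and the law of $(X,w)$ is the same for all such solutions.
\item[(ii)] If $2H(1+d/p)=1$ and $p>2$, then \eqref{main} has a non-anticipating weak solution.
\end{itemize}
In both cases, for almost every fixed path $w$, equation \eqref{main} has a weak solution on every bounded interval.
\end{theorem}

Thus the restriction $p>d$ in \eqref{old} disappears, and the condition on $H$ becomes $1/H>2+2d/p$. The second theorem shows that this is the threshold for well-posedness when $d\geq2$, and that the assumption $p\geq2$ is needed.

\begin{theorem}\label{thm:sharp}
Let $p\in[1,\infty]$ and $H\in(0,1)$.
\begin{itemize}
\item[(i)] Let $d\geq2$ and $2H(1+d/p)>1$. There is a compactly supported $\sigma\in L^p$ for which \eqref{main}, with $x_0=0$, has two non-anticipating weak solutions whose conditional laws given $w$ are almost surely mutually singular.
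\item[(ii)] In each of the following cases there are $x_0$ and a compactly supported $\sigma\in L^p$ such that, for almost every fixed path $w$, \eqref{main} has no weak solution:
\[
\text{\rm(a) } H>\tfrac12;\qquad
\text{\rm(b) } d\geq2,\ \tfrac1H<1+\tfrac{2(d-1)}p;\qquad
\text{\rm(c) } d\geq2,\ p<2.
\]
\end{itemize}
\end{theorem}

\begin{example}
Every bounded measurable $\sigma$ satisfies the assumptions of Theorem \ref{thm:main}(i) as soon as $H<1/2$, by taking $p$ large. Condition \eqref{old} always requires $H<2/(4+3d)$. At $H=1/2$ the process $Y$ is a diffusion with matrix $\mathrm{Id}+\sigma\sigma^*$, and uniqueness can fail for $d\geq3$ by \cite{Nad97}.

For the coefficient $\sigma(x)=|x|^{-\gamma}1_{0<|x|\leq K}\,\mathrm{Id}$ considered in \cite{BH22}, we obtain existence and uniqueness if $0<\gamma<d/2$ and $2H(1+\gamma)<1$.
\end{example}

\begin{rem}[What is not proved]
For $d\geq2$, the two theorems decide whether \eqref{main} is well posed for all $\sigma\in L^p$, except on the line $2H(1+d/p)=1$. On this line we prove only existence, and only for $p>2$. For existence alone, they place the critical value of $1/H$ between $1+2(d-1)/p$ and $2+2d/p$, an interval of length at most $2$; we do not determine it. For $d=1$ and $H\leq1/2$ we have no counterexample. Finally, uniqueness is proved among non-anticipating solutions, not among solutions that may use the future of $w$.
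\end{rem}

\subsection*{Notation}
Matrices carry the Hilbert--Schmidt norm $|\cdot|$ and inner product $A:A'$. We write $\g_v$ for the centred Gaussian density on $\R^d$ with covariance $v\,\mathrm{Id}$. We set $q=p/2$ and $\mu=Hd/q$, so that $\kappa=1-2H-\mu$. The norm of $L^q+L^\infty$ is denoted by $\norm{\cdot}_*$. By H\"older's inequality, for every $c>0$,
\begin{equation}\label{heat}
\sup_x\,(\g_{ch^{2H}}*|f|)(x)\leq Ch^{-\mu}\norm{f}_*,\qquad 0<h\leq T.
\end{equation}

\section{Tightness}
In this section $H<1/2$ and a basis is fixed. An \emph{It\^o process} is a process $X_t=x_0+\int_0^t\varsigma_sdB_s$ with $\varsigma$ progressive for $(\F_t)$ and almost surely square integrable. We always write $Y=X-w$. We say that $X$ is \emph{dominated by} a Borel function $g\geq0$ if $|\varsigma_s|^2\leq g(Y_s)$ for all $s$.

Let $F(s,x)$ depend measurably on the whole path $w$ and be of class $C^{1,2}$, uniformly bounded together with its derivatives. Let $r<t$, let $\Psi$ be bounded and $\F_r$-measurable, and suppose that $\E\int_0^t|\varsigma_s|^2ds<\infty$. By (A1), It\^o's formula gives
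\begin{equation}\label{ito}
\E[\Psi F(t,X_t)]-\E[\Psi F(r,X_r)]=\int_r^t\E\big[\Psi\,(\partial_sF+\tfrac12\varsigma_s\varsigma_s^*:D^2F)(s,X_s)\big]ds .
\end{equation}

Our estimates rest on the next lemma. It bounds the second derivative in \eqref{ito} by the effect of an independent Gaussian jump of $X$.

\begin{lemma}[One-step inequality]\label{lem:step}
Let $X$ be an It\^o process, and let $t\in(0,T]$ satisfy $\int_0^t(t-s)^{-2H}\E|\varsigma_s|^2ds<\infty$. Let $N$ be an independent standard Gaussian vector. For every Borel $G:C([t,T];\R^d)\to[0,\infty]$,
\begin{multline*}
\E\,G(X_t-w)\leq \E\,G(x_0-w)\\
+C_0\int_0^t(t-s)^{-2H}\,\E\big[|\varsigma_s|^2\,G(X_s+(t-s)^HN-w)\big]ds,
\end{multline*}
where $w$ is restricted to $[t,T]$ and $C_0=C_0(d,H)$.
\end{lemma}
\begin{proof}
Both sides are integrals of $G$ against finite Borel measures, so it suffices to consider bounded continuous $G\geq0$. Mollifying along constant paths, we may assume that $F(x)=G(x-w)$ is smooth with bounded derivatives. Write $F(x)=U(x-w_t,\bar w)$ with $\bar w=(w_u-w_t)_{u\geq t}$, and apply \eqref{ito} on $[0,t]$.

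Fix $s<t$, and put $h=t-s$ and $\mathcal H=\F_s\vee\sigma(\bar w)$. By Lemma \ref{lem:gauss}, the conditional density of $w_t-w_s$ given $\mathcal H$ is $\g_v(\cdot-\mathsf m)$, with $ch^{2H}\leq v\leq h^{2H}$. For such $v$,
\[
|D^2\g_v|\leq Cv^{-1}\g_{2v}\leq Ch^{-2H}\g_{v+h^{2H}}.
\]
Hence
\begin{align*}
\big|\E[D^2F(X_s)\,|\,\mathcal H]\big|&=\Big|\int U(Y_s-z,\bar w)D^2\g_v(z-\mathsf m)dz\Big|\\
&\leq Ch^{-2H}\,\E[G(X_s+h^HN-w)\,|\,\mathcal H].
\end{align*}
Since $\varsigma_s$ is $\mathcal H$-measurable, the claim follows.
\end{proof}

\begin{lemma}[Subcritical a priori bound]\label{lem:sub}
Let $\kappa>0$ and let $X$ be dominated by $g\in L^q+L^\infty$. For all Borel $f\geq0$ and $t\in(0,T]$,
\[
\E f(Y_t)\leq Ct^{-\mu}\norm{f}_*,
\]
where $C$ depends only on $d,H,q,T$ and a bound for $\norm{g}_*$.
\end{lemma}
\begin{proof}
Put $\psi(s)=\E|\varsigma_s|^2$. Apply Lemma \ref{lem:step} to $G(\zeta)=f(\zeta_t)$, and use \eqref{heat} for $w_t$ and for $(t-s)^HN$. This gives
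\begin{equation}\label{volterra}
\E f(Y_t)\leq C\norm{f}_*\Big(t^{-\mu}+\int_0^t(t-s)^{\kappa-1}\psi(s)ds\Big)
\end{equation}
whenever the right side is finite.

Suppose first that $\psi\in L^1$. Taking $f=g$, we get $\psi\leq At^{-\mu}+A\,t^{\kappa-1}*\psi$ almost everywhere, for a constant $A$. Iteration yields
\[
\psi(t)\leq\sum_{j\geq0}A^{j+1}\frac{\Gamma(\kappa)^j\Gamma(1-\mu)}{\Gamma(j\kappa+1-\mu)}t^{j\kappa-\mu}\leq Ct^{-\mu}\qquad\text{a.e.}
\]
In general, stop $X$ when $\int_0^\cdot|\varsigma_s|^2ds$ reaches a level $R$. The stopped process is still dominated by $g$, so the same bound for $\psi$ follows by letting $R\to\infty$. We conclude by inserting it in \eqref{volterra}.
\end{proof}

When $\kappa=0$ the kernel in \eqref{volterra} is not integrable. We then iterate Lemma \ref{lem:step} before estimating in space.

\begin{lemma}[Critical a priori bound]\label{lem:crit}
Let $\kappa=0$ and $q>1$. There is $\delta_0=\delta_0(d,H,q)>0$ with the following property. Let $X$ be dominated by $g=g_1+M$, where $M$ is a constant, $g_1\geq0$ is bounded and $\norm{g_1}_{L^q}\leq\delta_0$. Then for all Borel $f\geq0$,
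\[
\E\int_0^Tf(Y_t)dt\leq C(d,H,q,T,M)\norm{f}_* .
\]
\end{lemma}
\begin{proof}
Let $f$ be bounded. In Lemma \ref{lem:step}, bound $|\varsigma_s|^2$ by $g(Y_s)$. The last expectation is then at most $\E\,G'(X_s-w)$, where $G'(\zeta)=g(\zeta_s)\,\E\,G(\zeta+(t-s)^HN)$ is a Borel function on $C([s,T];\R^d)$. So the lemma can be applied again, at time $s$. Start from $G(\zeta)=f(\zeta_t)$. After $k$ steps the remainder is at most $\norm{f}_\infty(C\norm{g}_\infty)^k/\Gamma(1+k(1-2H))$, which tends to zero. Therefore
\[
\E f(Y_t)\leq\sum_{k\geq0}C_0^k\int_{0<t_1<\dots<t_k<t}\ \prod_{i=1}^kh_i^{-2H}\ \E\Big[f(S_{k+1})\prod_{i=1}^kg(S_i)\Big]dt_1\cdots dt_k .
\]
Here $t_0=0$, $t_{k+1}=t$, $h_i=t_{i+1}-t_i$, and
\[
S_i=x_0-w_{t_i}+\sum_{1\leq j<i}h_j^HN_j
\]
with independent copies $N_j$ of $N$.

Let $D=\mathrm{diag}(h_0^{2H},\dots,h_k^{2H})$. In each coordinate, the increments $S_{i+1}-S_i$, $0\leq i\leq k$, have covariance at most $3D$ by Lemma \ref{lem:neg}. The determinant of this covariance is at least $\det D$. Indeed, the first increment has variance $h_0^{2H}$, and each later one contains the fresh term $h_i^HN_i$. So the joint density of the increments is at most $\prod_{i=0}^k3^{d/2}\g_{3h_i^{2H}}(z_i)$. For $\lambda\geq1$ put
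\[
\mathcal K_\vartheta f=\int_0^\infty e^{-\lambda h}h^{-\vartheta}\,\g_{3h^{2H}}*f\,dh .
\]
Since $e^{-\lambda t}=\prod_ie^{-\lambda h_i}$, we obtain, with $C_1=C_1(d,H)$,
\begin{equation}\label{series}
\E\int_0^Te^{-\lambda t}f(Y_t)dt\leq\sum_{k\geq0}C_1^{k+1}\big(\mathcal K_0(g\mathcal K_{2H})^kf\big)(x_0).
\end{equation}

We have $\mu=1-2H<1$, that is $Hd<q$, so we may fix $r$ with $\max(1,Hd)<r<q$. As $r>Hd$, the operator $\mathcal K_0$ maps $L^r$ into bounded functions. As $1/H-2=d/q<d$, the kernel of $\mathcal K_{2H}$ is at most $C|y|^{d/q-d}$. By the Hardy--Littlewood--Sobolev inequality, $\mathcal K_{2H}$ maps $L^r$ to $L^{r^*}$, where $1/r^*=1/r-1/q$, uniformly in $\lambda$. H\"older's inequality now gives
\[
\norm{g\mathcal K_{2H}}_{L^r\to L^r}\leq C\delta_0+M\,\Gamma(1-2H)\lambda^{2H-1}.
\]
This is below $1/(2C_1)$ if we choose first $\delta_0$ small and then $\lambda$ large. So \eqref{series} yields $\E\int_0^Tf(Y_t)dt\leq C\norm{f}_{L^r}$, and by monotone convergence this holds for all Borel $f\geq0$.

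Finally, if $f\in L^q$ and $\eta=\norm{f}_{L^q}$, then $f\leq\eta+f1_{f>\eta}$ and $\norm{f1_{f>\eta}}_{L^r}\leq\eta$. The claim follows.
\end{proof}

Let $(\rho_\eps)$ be standard mollifiers and put $\sigma_\eps=\rho_\eps*\sigma\in C_b^\infty$. Let $X^\eps$ be the strong solution of \eqref{main} with coefficient $\sigma_\eps$.

\begin{lemma}[Bounds for the mollified problem]\label{lem:moll}
Under the assumptions of either part of Theorem \ref{thm:main}, there is a constant $C$ such that every $Y=Y^\eps$ satisfies
\begin{equation}\label{krylov}
\E\sup_{t\leq T}|Y_t|^2\leq C,\qquad \E\int_0^Tf(Y_t)dt\leq C\norm{f}_*\quad\text{for all Borel }f\geq0 .
\end{equation}
Moreover, $\E\int_0^T|\sigma-\sigma_\delta|^2(Y_t)dt\to0$ as $\delta\to0$, uniformly over all processes $Y$ satisfying \eqref{krylov}.
\end{lemma}
\begin{proof}
Write $\sigma=\sigma'+\sigma''$ with $\sigma'\in L^p$ and $\sigma''$ bounded. As $p<\infty$, we can make $\norm{\sigma'}_{L^p}$ as small as we like. The process $X^\eps$ is dominated by $2|\sigma'_\eps|^2+2\norm{\sigma''}_\infty^2$. So the second bound in \eqref{krylov} follows from Lemma \ref{lem:sub} or Lemma \ref{lem:crit}. The first follows from the second and Doob's inequality.

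If $Y$ satisfies \eqref{krylov}, then for every $R>0$,
\[
\E\int_0^T|\sigma-\sigma_\delta|^2(Y_t)dt\leq C\norm{\sigma'-\sigma'_\delta}_{L^p}^2+C\norm{\sigma''-\sigma''_\delta}^2_{L^p(B_R)}+CR^{-2}.
\]
Let $\delta\to0$ and then $R\to\infty$.
\end{proof}

The next lemma and Lemma \ref{lem:id} hold for all $H\in(0,1)$. They allow for small jumps, which we need in Section \ref{sec:counter}.

\begin{lemma}[Tightness]\label{lem:tight}
On a basis, let $X^k=x_0+\int_0^\cdot\varsigma^k_sdB_s+J^k$ and $Y^k=X^k-w$, where $J^k$ is adapted, c\`adl\`ag, and $\sup_t|J^k_t|\to0$ in probability. Suppose that some bounded Lipschitz functions $\sigma_\delta$ satisfy
\begin{equation}\label{approx}
\lim_{\delta\to0}\limsup_{k\to\infty}\Pp\Big(\int_0^T|\varsigma_s^k-\sigma_\delta(Y^k_s)|^2ds>\eta\Big)=0\qquad\text{for all }\eta>0 .
\end{equation}
Then a subsequence of $(X^k,B,w)$ converges in law, in the Skorokhod space, to a continuous process.
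\end{lemma}
\begin{proof}
A continuous local martingale is small in probability when its bracket is. Hence
\begin{equation}\label{small}
\lim_{\delta\to0}\limsup_{k\to\infty}\Pp\Big(\sup_{t\leq T}\Big|X^k_t-x_0-\int_0^t\sigma_\delta(Y^k_s)dB_s\Big|>\eta\Big)=0 .
\end{equation}
For fixed $\delta$, the integrals in \eqref{small} are tight in $C([0,T];\R^d)$ by Kolmogorov's criterion. So the continuous processes $X^k-J^k$ are tight as well.
\end{proof}

\section{Identification of the limit}
We identify the limit by Krylov's classical method \cite{Kry80}.

\begin{lemma}\label{lem:id}
Let $(X,B,w)$ be a limit in Lemma \ref{lem:tight}, equipped with its completed natural filtration, and let $Y=X-w$. If $\int_0^T|\sigma-\sigma_\delta|^2(Y_s)ds\to0$ in probability as $\delta\to0$, then $X$ is a non-anticipating weak solution.
\end{lemma}
\begin{proof}
Let $\Psi$ be a bounded continuous function of $(X,B,w)|_{[0,t]}$, and let $\phi,\phi'$ be bounded continuous functions on path space. Conditions (A1) and (A2) amount to
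\begin{align*}
\E[\Psi\phi(w)\phi'(B_{t+\cdot}-B_t)]&=\E[\Psi\phi(w)]\,\E[\phi'(B_{t+\cdot}-B_t)],\\
\E[\Psi\phi(w)]&=\E[\Psi\phi_t(w)],\qquad\text{where }\phi_t(w)=\E[\phi(w)|\F^w_t].
\end{align*}
These identities hold for each $X^k$, and they pass to the limit. For the second one, approximate $\phi_t$ in $L^1$ by continuous functions and use that the law of $w$ does not depend on $k$.

If adapted c\`adl\`ag integrands converge in law jointly with the driving Brownian motion, then so do their It\^o integrals \cite[Theorem 2.2]{KP91}. Applying this to $\sigma_\delta(Y^k)$, we deduce from \eqref{small} that $\int_0^\cdot\sigma_\delta(Y_s)dB_s\to X-x_0$ in probability as $\delta\to0$. By assumption, these integrals also converge to $\int_0^\cdot\sigma(Y_s)dB_s$.
\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{thm:main}]
Take independent $B$ and $w$ with their natural filtration, and put $X^k=X^{1/k}$ and $J^k=0$. Lemma \ref{lem:moll} gives \eqref{approx}, so there is a limit $(X,B,w)$. By Fatou's lemma, $Y$ satisfies the first bound in \eqref{krylov}, and also the second one for $f\in C_c$. The finite measure $A\mapsto\E\int_0^T1_A(Y_t)dt$ therefore has a density in the dual of $L^q$. Hence \eqref{krylov} holds for all Borel $f\geq 0$, possibly with a larger constant. Lemmas \ref{lem:moll} and \ref{lem:id} show that $X$ is a non-anticipating weak solution.

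Conditioning on $w$, for each $T\in\mathbb N$, gives the last assertion of the theorem.
\end{proof}

\section{Uniqueness in law}
In this section $\kappa>0$. Fix $\eps>0$ and put
\[
a=\sigma\sigma^*,\qquad b=\sigma_\eps\sigma_\eps^*,\qquad \mathcal A_s=\tfrac12b(x-w_s):D_x^2 .
\]
Note that $\norm{b}_*$ is bounded uniformly in $\eps$. Fix $t\in(0,T]$ and $\xi\in\R^d$, let $\bar w=(w_u-w_t)_{u\geq t}$, and consider a function
\begin{equation}\label{G}
G(x)=e^{i\xi\cdot w_t}\,U(x-w_t,\bar w),\qquad |U|\leq1 .
\end{equation}
Here $U$ is measurable, and smooth in its first variable with derivatives bounded uniformly in the second. For $s\leq t$ set $G^0_s=G$ and
\[
G^k_s=\int_{s<t_1<\dots<t_k<t}\mathcal A_{t_1}\cdots\mathcal A_{t_k}G\ dt_1\cdots dt_k .
\]
The next estimate involves no derivative of $b$ or of $U$.

\begin{lemma}\label{lem:iter}
For $k\geq0$, $s<t$ and every $\F_s$-measurable random vector $x$,
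\[
\big|\E[D^2G^k_s(x)\,|\,\F_s]\big|\leq C(t-s)^{(k+1)\kappa-1},
\]
where $C$ depends only on $k,d,H,q,T$ and bounds for $|\xi|$ and $\norm{b}_*$.
\end{lemma}
\begin{proof}
Fix $s=t_0<t_1<\dots<t_{k+1}=t$, and put $h_j=t_j-t_{j-1}$ and $Z_j=w_{t_j}-w_{t_{j-1}}$. For $z=(z_1,\dots,z_{k+1})$ let $y_j=x-w_s-z_1-\dots-z_j$. On functions of $y_j,\dots,y_{k+1}$ we have $D_x=-D_{z_j}$. So each entry of $D^2\mathcal A_{t_1}\cdots\mathcal A_{t_k}G(x)$ is a sum of $d^{2k}$ terms
\[
2^{-k}e^{i\xi\cdot(w_s+\sum_jz_j)}\ \partial^2_{z_1}\Big[b_1(y_1)\,\partial_{z_2}^2\big[\cdots b_k(y_k)\,\partial^2_{z_{k+1}}U(y_{k+1},\bar w)\big]\Big],
\]
evaluated at $z=Z$. Here each $b_j$ is an entry of $b$, and $\partial_{z_j}^2$ is a second order partial derivative in $z_j$.

Condition on $\F_s\vee\sigma(\bar w)$, and let $\pi$ be the conditional density of $Z$. Integrate by parts in $z_1$, then in $z_2$, and so on. Since $y_1,\dots,y_{j-1}$ do not depend on $z_j$, all derivatives fall on $e^{i\xi\cdot\sum_j z_j}\pi(z)$. By \eqref{density} and $|U|\leq1$, the conditional expectation of each term is bounded by
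\[
C\prod_{j=1}^{k+1}h_j^{-2H}\int\prod_{j=1}^k|b(y_j)|\prod_{j=1}^{k+1}\g_{2(k+1)h_j^{2H}}(z_j-\mathsf m_j)\,dz .
\]
Integrate in the order $z_{k+1},\dots,z_1$ and use \eqref{heat}. The result is at most $C\prod_{j=1}^{k+1}h_j^{\kappa-1}$. Integration over $t_1,\dots,t_k$ finishes the proof.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem \ref{thm:main}]
Let $X$ be any non-anticipating weak solution. Fix times $0<s_1<\dots<s_L=T$, vectors $\xi_j\in\R^d$ and functions $\phi_j\in C_b^\infty$ with $|\phi_j|\leq1$. Put
\[
\Theta(X)=\prod_{j=1}^L\phi_j(X_{s_j}-w_{s_j})\,e^{i\xi_j\cdot w_{s_j}} .
\]
Such expectations $\E\,\Theta(X)$ determine the law of $(X,w)$. The law of $(X^\eps,w)$ does not depend on the basis. So it suffices to prove that $\E\,\Theta(X^\eps)\to\E\,\Theta(X)$ as $\eps\to0$.

Let $\mathcal P$ be a partition of $[0,T]$ with mesh at most $h$ that contains all $s_j$. For $r\in\mathcal P$, let $X^{[r]}$ equal $X$ on $[0,r]$ and solve the equation with coefficient $\sigma_\eps$ on $[r,T]$, with the same $B$ and $w$. Then $X^{[0]}=X^\eps$ and $X^{[T]}=X$. All these processes are dominated by $|\sigma|^2+|\sigma_\eps|^2$, so Lemma \ref{lem:sub} applies to them with a constant independent of $\eps$ and $r$.

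Let $r<t$ be consecutive points of $\mathcal P$, and let $X'$ be either $X^{[r]}$ or $X^{[t]}$. Both processes agree with $X$ up to time $r$, and both solve the mollified equation after time $t$. By (A1) and the Markov property of that equation for fixed $w$,
\[
\E\,\Theta(X')=\E[\Psi\,G(X'_t)],
\]
with the same $\Psi$ and $G$ in both cases. Here $\Psi$ is the product of the factors of $\Theta$ with $s_j\leq r$. The function $G$ has the form \eqref{G}, with $\xi=\sum_{s_j\geq t}\xi_j$ and
\begin{gather*}
U(y,\bar w)=\E^B\prod_{s_j\geq t}\phi_j(\bar Y_{s_j})e^{i\xi_j\cdot\bar w_{s_j}},\\
\bar Y_u=y+\int_t^u\sigma_\eps(\bar Y_v)dB_v-\bar w_u ,
\end{gather*}
where $\E^B$ averages over $B$ only. Since $\sigma_\eps\in C_b^\infty$, the function $U$ is smooth in $y$, with derivatives bounded uniformly in $\bar w$.

Fix an integer $M>1/\kappa$ and let $V_s=\sum_{k<M}G^k_s$. Then $V_t=G$ and $\partial_sV_s=-\mathcal A_s(V_s-G_s^{M-1})$. Let $\alpha'_s$ be the diffusion matrix of $X'$. On $[r,t]$ it equals $b(Y'_s)$ if $X'=X^{[r]}$, and $a(Y_s)$ if $X'=X^{[t]}$. By \eqref{ito},
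\begin{multline*}
\E\,\Theta(X')-\E[\Psi V_r(X_r)]=\frac12\int_r^t\E\big[\Psi\,(\alpha'_s-b(Y'_s)):D^2V_s(X'_s)\big]ds\\
+\frac12\int_r^t\E\big[\Psi\,b(Y'_s):D^2G_s^{M-1}(X'_s)\big]ds .
\end{multline*}
The term $\E[\Psi V_r(X_r)]$ is the same for both choices of $X'$. On the right side we condition on $\F_s$ and use Lemma \ref{lem:iter}, together with the bound $\E|b(Y'_s)|\leq Cs^{-\mu}$ from Lemma \ref{lem:sub}. Subtracting the two identities and summing over $\mathcal P$, we get
\begin{equation}\label{lind}
|\E\,\Theta(X)-\E\,\Theta(X^\eps)|\leq C\sum_{[r,t]\in\mathcal P}\int_r^t(t-s)^{\kappa-1}\,\E|a-b|(Y_s)\,ds+Ch^{M\kappa-1},
\end{equation}
with $C$ independent of $\eps$ and $\mathcal P$.

By Lemma \ref{lem:sub}, $\E|a-b|(Y_s)\leq Cs^{-\mu}$. Moreover $\E|\sigma-\sigma_\eps|^2(Y_s)\to0$ for each $s>0$. For the $L^p$ part of $\sigma$ this follows from the same lemma. For the bounded part it follows by dominated convergence, because $Y_s$ has a density. Since $|a-b|\leq(|\sigma|+|\sigma_\eps|)|\sigma-\sigma_\eps|$, the sum in \eqref{lind} tends to zero as $\eps\to0$ with $\mathcal P$ fixed. Letting $h\to0$ afterwards completes the proof.
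\end{proof}

\section{Counterexamples}\label{sec:counter}
We now prove Theorem \ref{thm:sharp}. We take $n=1$; larger $n$ is obtained by adding zero columns to $\sigma$.

The main example is a diffusion that moves only in the radial direction. Without $w$, it can leave the origin along any line, like a Walsh Brownian motion \cite{BPY89}. We show that this freedom survives the perturbation when the coefficient is supercritical.

Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $m\geq1$, and $\gamma\geq0$ with $2H(1+\gamma)>1$, define
\[
\sigma^\gamma(y)=\chi(|y|)\,|y|^{-1-\gamma}y\quad\text{for }y\in\R^m\setminus\{0\},\qquad\sigma^\gamma(0)=0 .
\]
Choose $\beta<H$ such that $\nu:=\beta(1+\gamma)-\frac12\in(0,\frac12)$. In the next lemma, $w$ is a fixed path in $\R^m$ whose $\beta$-H\"older constant is at most an integer $K\geq1$. We write $y=x-w_t$ and
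\[
\mathcal L=\partial_t+\tfrac12\sigma^\gamma(y)\sigma^\gamma(y)^*:D_x^2 .
\]

\begin{lemma}[Lyapunov functions]\label{lem:lyap}
Let $\lambda\in\{-1,1\}$ and $\phi(y)=f(y)+\lambda|y|^{1+\nu}$, where $f$ is positively homogeneous of degree one and smooth away from $0$. There are a function $\Phi(t,x)$ and constants $C$ and $r_0\in(0,1)$, the constants depending on $w$ only through $K$, with the following properties.
\begin{itemize}
\item[(i)] $\Phi$ is bounded by $C$ and vanishes where $y=0$. Where $y\neq0$ it is $C^{1,2}$ and $|\nabla\Phi|\leq C$. Where $|y|\geq r_0$ we have $|\mathcal L\Phi|\leq C$.
\item[(ii)] For $0<|y|\leq r_0$,
\[
|\Phi(t,x)-\phi(y)|\leq\tfrac14|y|^{1+\nu},\qquad\lambda\,\mathcal L\Phi(t,x)\geq\tfrac\nu4|y|^{\nu-1-2\gamma}.
\]
\item[(iii)] There are $C^{1,2}$ functions $\Phi_k$ that vanish near $\{y=0\}$, agree with $\Phi$ for $|y|>2^{1-k}$, and satisfy $|\nabla\Phi_k|\leq C$ and $|\mathcal L\Phi_k|\leq C|y|^{-1-2\gamma}$.
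\end{itemize}
\end{lemma}
\begin{proof}
For $j\geq0$ let $\phi_j(y)=\phi(y)\big(\chi(2^j|y|)-\chi(2^{j+1}|y|)\big)$. Then $\sum_j\phi_j=\phi$ on $\{0<|y|\leq1\}$, and $|D^i\phi_j|\leq C2^{j(i-1)}$ for $i\leq3$. Extend $w$ by a constant after time $T$, and put
\[
\tau_j=(4K)^{-1/\beta}2^{-j(2+2\gamma)},\qquad w^j_t=\frac1{\tau_j}\int_t^{t+\tau_j}w_sds .
\]
Then $|w^j-w|\leq\frac142^{-j(1+2\nu)}$ and $|\dot w^j|\leq C2^{j(1+2\gamma-2\nu)}$. Define
\[
\Phi(t,x)=\sum_{j\geq0}\phi_j(x-w^j_t),
\]
and let $\Phi_k$ be the sum over $j\leq k$. The $j$-th term vanishes unless $2^{-j-2}\leq|y|\leq2^{-j+2}$. This gives (i) and (iii).

For $0<|y|<1$, the mean value theorem applied to each term gives
\[
|\Phi-\phi(y)|\leq C|y|^{1+2\nu},\qquad\big|\mathcal L\Phi-\tfrac12|y|^{-2\gamma}\partial_{rr}\phi(y)\big|\leq C|y|^{2\nu-1-2\gamma},
\]
where $\partial_{rr}$ is the second radial derivative. By homogeneity $\partial_{rr}f=0$, so $\partial_{rr}\phi=\lambda\nu(1+\nu)|y|^{\nu-1}$. Hence (ii) holds for small $r_0$.
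\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i)]
Take $m=d$. By assumption we can choose $\gamma\geq0$ with $2H(1+\gamma)>1$ and $\sigma:=\sigma^\gamma\in L^p$. Indeed, take $\gamma<d/p$ close to $d/p$ if $p<\infty$, and $\gamma=0$ if $p=\infty$. Fix a unit vector $e$.

\emph{Step 1: approximation.} Consider the basis generated by independent $B$ and $w$ and by an independent sequence of fair signs, which we include in $\F_0$. Let $X^\eps$ start from $0$ and solve \eqref{main}, with one modification. Whenever $|Y^\eps|\leq\eps^2$, including at time $0$, the process jumps by $\pm\eps e$ according to the next sign. Between jumps the coefficient is bounded and Lipschitz, so $X^\eps$ is well defined and the number $\mathcal N$ of jumps in $[0,T]$ is finite. Let $J^\eps_t$ be the sum of the jumps up to time $t$.

Condition on $w$, and take $\eps$ small in terms of $K=K(w)$. Let $\Phi$ be given by Lemma \ref{lem:lyap} for $\phi=|y|^{1+\nu}$. By part (ii) of that lemma, each jump increases $\Phi(t,X^\eps_t)$ by at least $\eps^{1+\nu}/2$. Since $\Phi$ is bounded, It\^o's formula gives
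\begin{equation}\label{occ}
\E\Big[\int_0^T|Y^\eps_s|^{\nu-1-2\gamma}ds+\eps^{1+\nu}\mathcal N\,\Big|\,w\Big]\leq C(K).
\end{equation}
Given $(B,w)$, the event $\{\mathcal N\geq i\}$ depends only on the first $i-1$ signs. By Doob's inequality,
\[
\E\big[\sup_t|J^\eps_t|^2\,\big|\,w\big]\leq4\eps^2\,\E[\mathcal N\,|\,w]\leq C(K)\eps^{1-\nu}.
\]

The functions $\sigma_\delta(y)=(1-\chi(|y|/\delta))\sigma(y)$ are bounded and Lipschitz, and
\[
|\sigma-\sigma_\delta|^2(y)\leq(2\delta)^{1-\nu}|y|^{\nu-1-2\gamma}.
\]
So \eqref{occ} implies \eqref{approx}, and Lemma \ref{lem:tight} provides a limit $(X,B,w)$. By \eqref{occ} and Fatou's lemma, $\int_0^T|Y_s|^{\nu-1-2\gamma}ds<\infty$ almost surely, where the integrand is $+\infty$ when $Y_s=0$. Thus $Y\not\equiv0$ almost surely, and $X$ is a non-anticipating weak solution by Lemma \ref{lem:id}.

\emph{Step 2: the limit remembers $e$.} Let $f_e(y)=|y|-(y\cdot e)^2/|y|$. This function is non-negative and Lipschitz, and it vanishes on the line $\R e$. Now let $\Phi$ correspond to $\phi=f_e-|y|^{1+\nu}$. Each jump changes $\Phi(t,X^\eps_t)$ by at most $C\eps^2-\eps^{1+\nu}/2$, which is negative for small $\eps$.

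Let $2\eps<r\leq r_0$, and stop when $|Y^\eps|$ reaches $r$. By Lemma \ref{lem:lyap}(ii), the stopped process $\Phi(t,X^\eps_t)+2r^{1+\nu}$ is a supermartingale given $w$. It dominates $f_e(Y^\eps_t)\geq0$, and it starts below $2r^{1+\nu}$. Consider the set of paths
\[
A_e(r)=\big\{y:\ f_e(y_t)\leq r/4\ \text{ for all $t$ with }\sup\nolimits_{s\leq t}|y_s|<r\big\}.
\]
The maximal inequality gives $\Pp(Y^\eps\notin A_e(r)\,|\,w)\leq8r^\nu$. Since $A_e(r)$ is closed under uniform convergence,
\[
\Pp(Y\notin A_e(r))\leq8r^\nu+\Pp\big(r_0(K(w))<r\big)\longrightarrow0\qquad\text{as }r\to0.
\]

Apply this to the first two coordinate vectors $e_1$ and $e_2$. By the Borel--Cantelli lemma, there is a sequence $r_j\to0$ such that, for $i=1,2$, the solution built from $e_i$ almost surely satisfies $Y\in A_{e_i}(r_j)$ for all large $j$. On the other hand, $f_{e_1}(y)+f_{e_2}(y)\geq|y|$. So a continuous path that starts at $0$ and lies in $A_{e_1}(r)\cap A_{e_2}(r)$ is bounded by $r/2$. As $Y\not\equiv0$, the two laws of $Y$ are carried by disjoint Borel sets. The same is then true of their conditional laws given $w$.
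\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(ii)]
In each case we fix a typical path $w$ and suppose that a weak solution exists.

\emph{Case (a).} Let $s_j=2^{-j}$ and $\ell_j=s_j/(4j^2)$ for $j\geq1$. Remove from $\R$, for every $j$, the open intervals of length $\ell_j$ centred at the points of $s_j(\mathbb Z+\frac12)$. The remaining set $F$ has positive measure in $(-\frac12,\frac12)$, so it has a density point $c$ there. Put
\[
x_0=ce_1,\qquad\sigma(y)=1_F(y_1)1_{|y|\leq1}\,e_1 .
\]
Let $w$ be $\beta$-H\"older with constant $K$, where $\beta>1/2$.

If $|Y^1_t-Y^1_s|\geq2s_j$, then $Y^1$ crosses a removed interval of length $\ell_j$ during $[s,t]$. The local martingale $X$ is constant during the crossing, so $\ell_j\leq K|t-s|^\beta$. Hence $X^1$ moves by at most $3s_j$ on every time interval of length $h_j=(\ell_j/2K)^{1/\beta}$. Since $s_j^2/h_j\to0$, the quadratic variation of $X^1$ vanishes. Thus $X\equiv x_0$ and $\int_0^T|\sigma(x_0-w_t)|^2dt=0$.

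But $\Pp(\sigma(x_0-w_t)\neq0)\to1$ as $t\to0$, because $c$ is a density point of $F$. So the last integral is positive for almost every $w$, a contradiction.

\emph{Case (b).} By case (a) we may assume $H\leq1/2$. We can then choose $\gamma>1/(2H)-1\geq0$ with $(\gamma+\frac12)p<d-1$. Write $y=(y_1,y')$, take $m=d-1$ and $x_0=0$, and put
\[
\sigma(y)=1_{\{|y|\leq1,\ y'\neq0\}}\begin{pmatrix}|y'|^{-\gamma-1/2}\\ \sigma^\gamma(y')\end{pmatrix}\in L^p .
\]
Apply Lemma \ref{lem:lyap} to the path $w'$ and to $\phi(y')=|y'|-|y'|^{1+\nu}$. After decreasing $r_0$, we have $\Phi\geq|y'|/2$ for $|y'|\leq r_0$. Let $\tau>0$ be the exit time of $Y$ from $B_{r_0}$, or $T$ if this is smaller. The definition of a solution requires
\[
\int_0^\tau|Y'_s|^{-1-2\gamma}1_{Y'_s\neq0}\,ds<\infty .
\]
By part (iii) of the lemma and dominated convergence, we can let $k\to\infty$ in It\^o's formula for $\Phi_k(t,X'_t)$ on $[0,\tau]$. By part (ii), the limit $\Phi(t\wedge\tau,X'_{t\wedge\tau})$ is a local supermartingale. It is non-negative and starts at $0$, so it vanishes.

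Hence $Y'=0$ on $[0,\tau]$. It follows that $\sigma(Y)=0$, $X=0$ and $w'=0$ on $[0,\tau]$. Almost no path $w$ has this property.

\emph{Case (c).} Let $(c_j)$ be dense in $\R$, and let $g(z)=\sum_j2^{-j}|z-c_j|^{-1/2}$, redefined as $0$ where the sum is infinite. Then $g\in L^p_{\rm loc}$, but $g^2$ is not integrable on any interval. Put $x_0=0$ and $\sigma(y)=1_{|y|\leq1}\,g(y_2)e_1$. Then $Y^2=-w^2$. Almost surely, this path has a jointly continuous local time $L$ \cite{GH80}. If $\tau>0$ is the exit time of $Y$ from the unit ball, or $T$ if this is smaller, then
\[
\int_0^\tau|\sigma(Y_s)|^2ds=\int_\R g(z)^2L_\tau(z)dz=\infty,
\]
because $L_\tau$ is continuous and not identically zero. This is a contradiction.
\end{proof}

\section{Appendix}
\subsection*{Conditional laws of fractional increments}
The following lemma is a form of two-sided local nondeterminism. The Fourier argument is that of Pitt \cite{Pit78}.

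\begin{lemma}\label{lem:gauss}
On a basis, let $0\leq t_0<\dots<t_k\leq T$, and put $h_j=t_j-t_{j-1}$, $Z_j=w_{t_j}-w_{t_{j-1}}$ and $D=\mathrm{diag}(h_j^{2H})$. Given $\F_{t_0}\vee\sigma(w_u-w_{t_k}:u\geq t_k)$, the vector $Z$ is Gaussian. It has a random mean $\mathsf m$ and a deterministic covariance $\Sigma\otimes\mathrm{Id}$, where
\[
c_Hk^{-1}D\leq\Sigma\leq kD .
\]
Its conditional density $\pi$ satisfies, for all multi-indices with $|\alpha_j|\leq2$,
\begin{equation}\label{density}
|\partial_{z_1}^{\alpha_1}\cdots\partial_{z_k}^{\alpha_k}\pi(z)|\leq C(k,d,H)\prod_{j=1}^kh_j^{-H|\alpha_j|}\,\g_{2kh_j^{2H}}(z_j-\mathsf m_j).
\end{equation}
\end{lemma}
\begin{proof}
By (A2) we may replace $\F_{t_0}$ by $\F^w_{t_0}$. We are then conditioning a Gaussian vector on a jointly Gaussian family, and the coordinates of $w$ are independent. Conditioning reduces the covariance, so the upper bound follows from the Cauchy--Schwarz inequality.

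For $\xi\in\R^k$, the number $\xi^*\Sigma\xi$ is an infimum of variances $\mathrm{Var}\int\varphi\,dw^1$, taken over step functions $\varphi$ that equal $\xi_j$ on $(t_{j-1},t_j]$ for all $j$. By the spectral representation of fractional Brownian motion \cite[Section 7.2]{ST94},
\[
\mathrm{Var}\int\varphi\,dw^1=c\int_\R|\hat\varphi(\lambda)|^2|\lambda|^{1-2H}d\lambda .
\]
Fix $\psi\in C_c^\infty(0,1)$ with integral one, and let $\psi_j(u)=\psi((u-t_{j-1})/h_j)$. By Plancherel's identity and the Cauchy--Schwarz inequality,
\begin{align*}
\xi_j^2h_j^2=\Big(\int\varphi\psi_j\Big)^2&\leq C\,\Big(\mathrm{Var}\int\varphi\,dw^1\Big)\int_\R|\hat\psi_j(\lambda)|^2|\lambda|^{2H-1}d\lambda\\
&=C'h_j^{2-2H}\,\mathrm{Var}\int\varphi\,dw^1 .
\end{align*}
Hence $\xi^*\Sigma\xi\geq c_H\max_j\xi_j^2h_j^{2H}$, which gives the lower bound.

After the substitution $z_j=\mathsf m_j+h_j^Hz_j'$, the covariance has its spectrum in $[c_H/k,k]$. This yields \eqref{density}.
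\end{proof}

\subsection*{Negative correlation of increments}

\begin{lemma}\label{lem:neg}
Let $H\leq1/2$. In each coordinate, the covariance matrix $\Sigma^0$ of the increments of $w$ over a partition of $[0,t]$ is at most twice its diagonal.
\end{lemma}
\begin{proof}
The off-diagonal entries of $\Sigma^0$ are non-positive, since $u\mapsto u^{2H}$ is concave. The row sums are non-negative, since for $0\leq u\leq v\leq t$,
\[
2\,\mathrm{Cov}(w^1_v-w^1_u,w^1_t)=v^{2H}-u^{2H}+(t-u)^{2H}-(t-v)^{2H}\geq0 .
\]
So $\sum_j|\Sigma^0_{ij}|\leq2\Sigma^0_{ii}$, and therefore $\xi^*\Sigma^0\xi\leq\sum_{i,j}\xi_i^2|\Sigma^0_{ij}|\leq2\sum_i\xi_i^2\Sigma^0_{ii}$.
\end{proof}

\end{document}
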